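\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tO}{\widetilde O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Time-periodic vacuum spacetimes in four dimensions]{Time-periodic solutions to the vacuum Einstein equations with negative cosmological constant in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $3+1$ vacuum Einstein equations with negative cosmological constant have smooth, geodesically complete, horizonless solutions that are periodic in time but not stationary, and whose conformal boundary is static and flat. They are standing gravitational waves on the anti-de Sitter soliton, of a kind previously found only numerically, and they exist near every sufficiently high normal mode of the polarised symmetry class. The problem is quasilinear and has small divisors. Nevertheless, we reduce it to one scalar equation by the contraction principle in weighted $\ell^1$ spaces. This is possible because an arithmetic obstruction keeps the resonances of the coordinates apart from those of the waves. The proof needs no computer assistance.
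\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
A negative cosmological constant confines gravitational waves. One therefore expects the vacuum equations
\begin{equation}\label{eq:Einstein}
\operatorname{Ric}(g)=-3g
\end{equation}
to have regular solutions that oscillate periodically without any forcing from infinity. Such solutions are called geons. We look for them in four dimensions, among the metrics
\begin{equation}\label{eq:metric}
g=e^{2\sigma}(-dt^2+dx^2)+A^2d\varphi^2+B^2dy^2 ,
\end{equation}
where $\sigma,A,B$ depend on $(t,x)$. The $\varphi$-circle shrinks to a point on the axis $x=0$, and the other end of the $x$-interval is conformal infinity. The basic static example is the anti-de Sitter (AdS) soliton of Horowitz and Myers \cite{HM},
\begin{equation}\label{eq:soliton}
e^\sigma=B=\frac1z,\qquad A=\frac az,\qquad a=\sqrt{1-z^3},\qquad x=\int_z^1\frac{dz}{\sqrt{1-z^3}} .
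\end{equation}
Its boundary lies at $x=\ell=\frac13\mathrm B(\frac13,\frac12)=1.402\ldots$, where $\mathrm B$ is the beta function. A common rescaling of $t$ and $x$ moves the boundary to $x=\pi$.

We write $\partial_\pm=\partial_x\pm\partial_t$, $\Box=\partial_+\partial_-$ and $\nabla f\cdot\nabla g=f_xg_x-f_tg_t$. The symbols $|\nabla f|^2$ and $\nabla\cdot$ refer to the same flat Lorentzian metric. For a constant $\nu$, consider the system
\begin{equation}\label{eq:reduced}
\begin{gathered}
\Box(AB)=6ABe^{2\sigma},\qquad \nabla\cdot\big(AB\,\nabla\log(A/B)\big)=0,\\
\partial_\pm^2(AB)-2\partial_\pm\sigma\,\partial_\pm(AB)-2\partial_\pm A\,\partial_\pm B=-2\nu .
\end{gathered}
\end{equation}
For $\nu=0$ these are the $\varphi\varphi$, $yy$ and null-null components of \eqref{eq:Einstein}. The one remaining component follows from the Bianchi identity wherever $d(AB)\neq0$. For $\nu>0$ the system describes two opposite beams of null dust. We use that case only to build approximate solutions.

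\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $(\mathbb T,g_{\mathbb T})$ be a flat two-torus. For every sufficiently large integer $n$ there is an uncountable set $\mathcal O_n\subset(n,n+\frac14)$ with the following property. For each $\Omega\in\mathcal O_n$, equation \eqref{eq:Einstein} has a smooth solution on $\mathbb R\times\mathbb R^2\times\mathbb S^1$ of the form \eqref{eq:metric}, with $0\le x<\pi$, such that:
\begin{enumerate}
\item[(i)] $t\mapsto t+2\pi/\Omega$ is an isometry, but $g$ has no timelike Killing field;
\item[(ii)] $(\pi-x)^2g$ extends to a smooth Lorentzian metric up to $x=\pi$, and the induced boundary metric is conformal to $-dT^2+g_{\mathbb T}$;
\item[(iii)] $g$ is geodesically complete, and every point lies in both the causal past and the causal future of the boundary.
\end{enumerate}
As $n\to\infty$, the ratios of $e^\sigma,A,B$ to the corresponding functions of the rescaled AdS soliton tend uniformly to $1$.
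\end{theorem}

To our knowledge, this is the first existence proof for regular, non-stationary, time-periodic vacuum spacetimes in four dimensions with a static conformal boundary. The theorem does not cover the low modes of the soliton, nor geons with spherical conformal infinity.

\subsection{Previous work}
Asymptotically flat time-periodic vacuum spacetimes are stationary near infinity \cite{AS}. For a negative cosmological constant, Anderson \cite{An} recorded the existence of periodic, non-stationary vacuum solutions as an open question. Much evidence for them has appeared since. Near global AdS, geons have been constructed perturbatively and numerically \cite{DHS,HS,Ro}, as have periodic solutions with a scalar field \cite{MR}. On the five-dimensional AdS soliton they were obtained perturbatively in \cite{HH} and numerically in \cite{GIM}, where the extra dimension allows a reduction to ordinary differential equations. In four dimensions, the dynamics of the metrics \eqref{eq:metric} was simulated in \cite{CLT}. The closest work to ours is that of Biasi, Mas and Serantes \cite{BMS}. They computed periodic solutions on the four-dimensional soliton numerically, both with and without driving at the boundary.

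Periodic solutions are known rigorously for semilinear model equations on a fixed background, see \cite{CS1} for small solutions and \cite{FM} for large ones. For the self-gravitating scalar field, \cite{CS2} analyses the coefficients of the formal expansion. Chru\'sciel \cite{Ch} proposed a construction of periodic solutions by analytic continuation. As far as we know, it does not give non-stationary examples with a static boundary.

\subsection{Novel aspects}
Several of our tools are borrowed. Like Arioli and Koch \cite{AK} and Ficek and Maliborski \cite{FM}, we fix the frequency in advance by an arithmetic condition and contract around an approximate solution in a weighted $\ell^1$ Fourier algebra. Badly approximable frequencies were used for semilinear waves in \cite{LS,Ba}. We treat the coordinates through the logarithms of their derivatives, as in the theory of circle maps \cite{He}, and we use the standard null form identity, cf.\ \cite{Kl}. That short waves gravitate like null dust is well known \cite{Bu}; see \cite{SW} for standing cylindrical waves.

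Two further ideas are needed for the Einstein equations. The first concerns the small divisors, of which there are two families. Those of the coordinates are small when $m\Omega$ is near $\mathbb Z$, and those of the waves when $|m|\Omega$ is near $\mathbb Z+\frac14$. Each family costs one derivative, and the equations do not make up for both losses. However, no harmonic is resonant in both senses. We build this fact into the weights, and then no derivative is lost.

The second concerns the normal frequencies, whose arithmetic is unknown and cannot be adjusted by a parameter. Near a high mode, admissible frequencies are so dense that the nonlinear frequency shift reaches one of them. We compute this shift in the high-frequency limit and prove that it does not vanish.

\subsection{Outline}
Section~\ref{sec:frame} rewrites the equations, introduces the frequencies and the spaces, and deduces Theorem~\ref{thm:main} from a technical statement, Theorem~\ref{thm:tech}. Section~\ref{sec:est} solves all the equations except a single scalar one, which is treated in Section~\ref{sec:bif}. The appendices deal with the static backgrounds.

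\section{Framework and strategy of the proof}\label{sec:frame}

\subsection{Preliminaries}
Let $(\sigma_\mu,A_\mu,B_\mu)$ be a static solution of \eqref{eq:reduced} with $\nu=\mu$, and suppose that $R:=A_\mu B_\mu$ has $R'>0$. Put $p=1/R'$, and let $k$ be the constant $R\,(\log(A_\mu/B_\mu))'$. We introduce new unknowns $X,\psi,M$ by
\begin{equation}\label{eq:ansatz}
A=A_\mu(X)e^{-\psi},\qquad B=B_\mu(X)e^{\psi},\qquad
e^{2\sigma}=\frac{e^{2\sigma_\mu(X)}|\nabla X|^2}{1-p(X)M},
\end{equation}
where $\partial_\pm X>0$ and $p(X)M<1$. Set
\[
T_\pm=\frac{R(X)(\partial_\pm\psi)^2}{\partial_\pm X},\qquad
\Gamma_\pm=\Gamma_x\pm\Gamma_t=-2k\,\partial_\pm\psi+2T_\pm-2\mu\,\partial_\pm X .
\]
Here $\Gamma_x,\Gamma_t$ are components, not derivatives. Background functions written without an argument are evaluated at $x$.

\begin{lemma}\label{lem:red}
The functions \eqref{eq:ansatz} solve \eqref{eq:reduced} if
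\begin{align}
\Box X&=F|\nabla X|^2,\qquad F=-\frac{p'(X)M}{1-p(X)M},\label{eq:X}\\
\nabla\cdot(R(X)\nabla\psi)&=\tfrac k2\,\Box X,\label{eq:psi}\\
\partial_\pm M&=(1-p(X)M)\,(\Gamma_\pm+2\nu/\partial_\pm X).\label{eq:M}
\end{align}
\end{lemma}

\begin{proof}
We have $AB=R(X)$, $R''=6Re^{2\sigma_\mu}$ and $p'=-p^2R''$. Hence the first two equations of \eqref{eq:reduced} are \eqref{eq:X} and \eqref{eq:psi}. By \eqref{eq:X},
\[
2\partial_\pm\sigma=2\sigma_\mu'(X)\partial_\pm X+\frac{\partial_\pm^2X}{\partial_\pm X}+\frac{p(X)\partial_\pm M}{1-p(X)M}.
\]
Also $\partial_\pm A\,\partial_\pm B=(A_\mu'B_\mu')(X)(\partial_\pm X)^2+(k\partial_\pm\psi-T_\pm)\partial_\pm X$. The left side of the third equation is therefore $\partial_\pm X\,[\Gamma_\pm-\partial_\pm M/(1-p(X)M)]$.
\end{proof}

Outside Appendix~\ref{app:A} we take $\nu=0$ in \eqref{eq:M}. Thus the metric \eqref{eq:ansatz} is an exact vacuum metric, whatever the value of $\mu$. The backgrounds are supplied by the next lemma, proved in Appendix~\ref{app:A}.

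\begin{lemma}\label{lem:bg}
For small $|\mu|$ there are static solutions as above on $0<x<\pi$, equal to the rescaled soliton when $\mu=0$. The functions $(\pi-x)A_\mu/x$, $(\pi-x)B_\mu$ and $(\pi-x)e^{\sigma_\mu}$ are positive and analytic in $(x,\mu)$ for $0\le x\le\pi$. At the two ends,
\begin{equation}\label{eq:ends}
R=kx\,\big(1+O(x^2)\big),\qquad R=\mathrm{const}\cdot(\pi-x)^{-2}\big(1+O((\pi-x)^2)\big).
\end{equation}
\end{lemma}

Put $r=\sqrt R$ and $d=\sin x$. Then $r\gtrsim x^{1/2}$, $p(0)=1/k$, $p(\pi)=0$ and $|p'|\lesssim d$. The function $p'/R$ is analytic on $[0,\pi]$ and vanishes to fourth order at $\pi$. We impose the boundary conditions
\begin{equation}\label{eq:bc}
X(t,0)=0,\quad X(t,\pi)=\pi,\quad \psi(t,\pi)=0,\quad M(t,0)=k\big(1-e^{2\psi(t,0)}\big).
\end{equation}
Define $\xi,\zeta,b$ by
\[
X=x+\xi,\qquad \xi=\zeta\sin x,\qquad R(X)=R\,(1+b)^2,
\]
and let
\[
L_0\psi=\frac1R\nabla\cdot(R\nabla\psi),\quad V=\frac{k^2p'}R,\quad L=L_0-V,\quad
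\cQ(b,\psi)=bL_0\psi+2\nabla b\cdot\nabla\psi .
\]
The defect in \eqref{eq:psi} is
\begin{equation}\label{eq:E}
\cE:=\nabla\cdot(R(X)\nabla\psi)-\tfrac k2\Box X=R(1+b)\big(L_0\psi+\cQ(b,\psi)\big)-\tfrac k2\Box X .
\end{equation}
When \eqref{eq:X} holds, $\cE=R(1+b)(L\psi-f)$, where
\begin{equation}\label{eq:f}
\begin{gathered}
f=S-V\psi-\cQ(b,\psi),\\
S=-\frac k2\,\frac{p'(X)}{R(X)}(1+b)|\nabla X|^2\widehat M,\qquad \widehat M=\frac{M}{1-p(X)M}.
\end{gathered}
\end{equation}

The normal modes solve $-R^{-1}(Re')'+Ve=\omega^2e$, with $e$ bounded at $0$ and $e(\pi)=0$. We normalise them in the product $(f,g)=\int_0^\pi fgR\,dx$. The function $re$ solves a Schr\"odinger equation with potential
\begin{equation}\label{eq:U}
U=\frac{r''}r+V=-\frac1{4x^2}+\frac2{(\pi-x)^2}+U_1(x,\mu),
\end{equation}
where $U_1$ is analytic by \eqref{eq:ends}. Let $I(\mu)$ be the Hadamard finite part of $\int_0^\pi U\,dx$. In Appendix~\ref{app:B} we verify that, at $\mu=0$,
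\begin{equation}\tag{$*$}
\text{zero is not an eigenvalue},\qquad I<0,\qquad \gamma:=\frac1\pi\Big(\frac1{4k}-\frac{dI}{d\mu}\Big)>0 .
\end{equation}
The following lemma is proved in Section~\ref{sec:Linv}.

\begin{lemma}\label{lem:spec}
The large eigenvalues can be labelled $\omega_j^2$ so that, uniformly in $\mu$,
\begin{equation}\label{eq:omega}
\omega_j=j+\frac14+\frac{I(\mu)}{2\pi j}+o\Big(\frac1j\Big),\qquad \partial_\mu\omega_j^2=\frac{I'(\mu)}\pi+o(1).
\end{equation}
The eigenfunctions satisfy $r(j|e_j|+|e_j'|)\lesssim j\min(1,jd)^{1/2}$ and
\begin{equation}\label{eq:WKB}
r\Big(e_j-\frac{i\,e_j'}{\omega_j}\Big)=\sqrt{\frac2\pi}\,\exp\Big(i\omega_jx-\frac{i\pi}4\Big)+O\Big(\frac{\log j}{1+jd}\Big).
\end{equation}
\end{lemma}

We now choose the frequencies. Fix a small absolute constant $\theta>0$; Section~\ref{sec:bif} determines how small. Let $\mathcal B$ be the set of real $\vartheta$ with $|j\vartheta-m|\ge1/(4j)$ for all integers $m$ and $j\geq1$. It is invariant under integer shifts and contains the uncountably many numbers whose partial quotients are all $1$ or $2$. Write $\omega_n(0)=n+\frac14-\frac1{4Y_n}$. By \eqref{eq:omega} and $(*)$, $Y_n/n$ has a positive limit. With $Q=\lceil n^{1-\theta}\rceil$, set
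\[
\mathcal O_n=\Big\{n+\frac14-\frac1{4Y}:\ QY\in\mathcal B,\ \ 1\le Q(Y_n-Y)\le2\Big\}.
\]
From now on $n$ is large, $\Omega\in\mathcal O_n$, $h=1/\Omega$ and $h^2\le\mu\le h^{2-2\theta}$. Implicit constants do not depend on $n$, $\Omega$, $\mu$, or the parameter $\rho$ introduced below. By construction,
\begin{equation}\label{eq:gap}
\omega_n(0)^2-\Omega^2\asymp h^{2-\theta}.
\end{equation}
For $m\in\mathbb Z$ put
\[
\jb m=\max(1,|m|\Omega),\qquad s_m=|\sin\pi m\Omega|,\qquad c_m=|\cos2\pi m\Omega| .
\]
For $m\ne0$, let $\omega_{j(m)}$ be a normal frequency nearest to $|m|\Omega$, and let $\delta_m$ be their distance.

\begin{lemma}\label{lem:div}
We have $s_m\gtrsim1/\jb m$ for $m\neq0$, $c_m\gtrsim1/\jb m$ for all $m$, and $\delta_m\gtrsim c_m$ for $|m|\ge2$. Moreover $\delta_2,\delta_3,s_1,s_2,c_2\gtrsim1$ and $c_1\lesssim h$.
\end{lemma}

\begin{proof}
Let $m\ge1$ and let $j$ be an integer nearest to $m/Y$. If $j\geq1$, then $j\le2m/Y$ and $|m/Y-j|\ge1/(4jQY)\ge1/(8Qm)$. Since $Q=o(Y)$,
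\[
\operatorname{dist}\big(m\Omega,\tfrac14\mathbb Z\big)\ge\frac14\min\Big(\frac mY,\frac1{8Qm}\Big)\ge\frac{\min(m^2,4)}{4mY}.
\]
This gives the bounds on $s_m$ and $c_m$. By \eqref{eq:omega}, the distance from $\omega_{j(m)}$ to $\mathbb Z+\frac14$ is $(1+o(1))/(4mY)$. For $m\ge2$ it follows that $\delta_m\ge\frac23\operatorname{dist}(m\Omega,\mathbb Z+\frac14)\gtrsim c_m$. The last assertions follow from $\Omega=n+\frac14+O(h)$.
\end{proof}

\subsection{Functional setting}
Let $\rho\geq2$ and $\kappa_l=\max(1,|l|/\sqrt h)$. Define the even sequences
\begin{gather*}
u_m=c_m+\sqrt h,\qquad v_m=1+\frac{s_m}{\sqrt h}+\sup_{l\in\mathbb Z}\frac{\sqrt h}{c_{m+l}\,\kappa_l},\\
\alpha_m=\rho^{|m|}\jb m^{1+\theta}u_m,\qquad \beta_m=\rho^{|m|}\jb m^{1+\theta}v_m .
\end{gather*}
The waves will be measured with $\alpha$ and the coordinates with $\beta$. The inequalities \eqref{eq:W1} below express the separation of the two families of small divisors.

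\begin{lemma}\label{lem:weights}
We have $\alpha_0\asymp\beta_0\asymp1$ and
\begin{equation}\label{eq:W1}
\alpha_m/c_m\le\beta_m\lesssim\jb m s_m\,\alpha_m\qquad(m\neq0).
\end{equation}
If $|l|\le|q|$, $m=q+l$ and $\chi=\max(1,\jb q/\jb m)$, then
\begin{gather}
\chi\jb l^\theta\alpha_m\lesssim\alpha_q\alpha_l,\qquad \chi\jb l^\theta\beta_m\lesssim\beta_q\alpha_l,\label{eq:W2}\\
\jb l\,\alpha_m\lesssim\alpha_q\beta_l .\label{eq:W3}
\end{gather}
\end{lemma}

\begin{proof}
Taking $l=0$ in the supremum gives $v_m\ge u_m/c_m$. Since $\sqrt h\jb l\le\kappa_l$, we have $v_0\lesssim1$. Now let $m\neq0$. From $|c_{m+l}-c_l|\le2s_m$ we see that either $c_{m+l}\ge c_l/2$ or $s_m\ge c_l/4$. Also $1/c_{m+l}\lesssim\jb m+\jb l$. In both cases Lemma~\ref{lem:div} gives
\[
1/c_{m+l}\lesssim\jb l\jb m s_m ,
\]
and hence $v_m\lesssim\jb m s_m$. This proves \eqref{eq:W1} if $c_m\ge\frac12$. If $c_m<\frac12$, then $s_m\ge\frac12$, and the bound $1/c_{m+l}\lesssim\jb m+\jb l$ gives $v_m\lesssim\sqrt h\jb m\lesssim\jb m s_mu_m$.

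For \eqref{eq:W2}, note that $u_{q+l}\lesssim\kappa_lu_q$, and that $v_{q+l}\lesssim\kappa_lv_q$ because $\kappa_{l+l'}\le2\kappa_l\kappa_{l'}$. Combine this with $\chi\jb m^{1+\theta}\lesssim\jb q^{1+\theta}$ and $\alpha_l\ge\rho^{|l|}\kappa_l\jb l^\theta$. For \eqref{eq:W3}, use $u_{q+l}\le u_q+2s_l\le2u_qv_l$.
\end{proof}

We expand functions as $g=\sum_m g_m(x)e^{im\Omega t}$, with coefficients continuous on $(0,\pi)$. Operators acting on a coefficient $g_m$ are understood with $\partial_t=im\Omega$. Put
\begin{align*}
|f_m|_S&=\sup d^{1-\theta}r|f_m|,\\
|\psi_m|_P&=\sup\frac{r\,(\jb m|\psi_m|+|\psi_m'|)}{\min(1,\jb md)^\theta}+|L_0\psi_m|_S,\\
|b_m|_J&=\sup\,(d+\jb m^{-1})(\jb m|b_m|+|b_m'|)+\jb m^{-1}\|L_0b_m\|_{L^1(dx)} .
\end{align*}
Our Banach spaces are defined by the norms
\begin{gather*}
\|g\|_{\cC}=\sum\alpha_m\sup|g_m|,\qquad \|g\|_{\cN}=\sum\beta_m\sup|g_m|,\qquad \|g\|_{\cC'}=\|d^{1-\theta}g\|_{\cC},\\
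\|\psi\|_{\cP}=\sum\alpha_m|\psi_m|_P,\qquad \|b\|_{\cJ}=\sum\beta_m|b_m|_J,\qquad \|F\|_{\cF}=\|F/d\|_{\cC}+\|\nabla F\|_{\cC},\\
\|f\|_{\cS}=\sum\alpha_m|f_m|_S+\sum_{|m|\ge2}\frac{\alpha_m}{\delta_m}\,|(f_m,e_{j(m)})| .
\end{gather*}
Elements of $\cP$ and $\cF$ are also required to be even in $t$.

We have $\cJ\subset\cN\subset\cC$, and these three spaces are algebras with uniform constants. For $\cC$ and $\cN$ this is \eqref{eq:W2}. For $\cJ$ we also use, in the notation of Lemma~\ref{lem:weights},
\begin{equation}\label{eq:Jalg}
|b_q\tilde b_l|_J\lesssim\chi\,|b_q|_J|\tilde b_l|_J ,
\end{equation}
which follows from the Leibniz rule and $\int(d+\jb q^{-1})^{-2}dx\lesssim\jb q$. Lemma~\ref{lem:div}, \eqref{eq:W1} and $|re_j|\lesssim1$ give
\begin{equation}\label{eq:embed}
\|f\|_{\cS}\lesssim\|d^{1-\theta}rf\|_{\cN},\qquad \|d^{1-\theta}g\|_{\cN}\lesssim\|g\|_{\cC}+\|g_t\|_{\cC'} .
\end{equation}
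Finally, $r\gtrsim x^{1/2}$ and integration of $\psi_m'$ over $x\le1/\jb m$ give
\begin{equation}\label{eq:sup}
\sup|\psi_m|\lesssim\jb m^{-1/2}|\psi_m|_P,\qquad \|\psi\|_{\cC}+\|r\nabla\psi\|_{\cC}+\|\nabla\psi\|_{\cC'}\lesssim\|\psi\|_{\cP}.
\end{equation}

\subsection{Proof of the main result}
Sections~\ref{sec:est} and \ref{sec:bif} establish the following statement.

\begin{theorem}\label{thm:tech}
Let $\rho=2$, let $n$ be large and let $\Omega\in\mathcal O_n$. For some $\mu\in[h^2,h^{2-2\theta}]$, the system \eqref{eq:X}--\eqref{eq:M} with $\nu=0$ and the conditions \eqref{eq:bc} has a real $2\pi/\Omega$-periodic solution with
\[
\|\psi\|_{\cP}+\|M\|_{\cC}+\|\nabla\xi\|_{\cC}\lesssim h^{1/2-2\theta},\qquad dX\wedge d\psi\not\equiv0 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $g$ by \eqref{eq:ansatz}. Thanks to the exponential weights, all $t$-derivatives of $\psi$, $M$, $\nabla X$ are bounded, and those of $r\nabla\psi$ are $O(d^\theta)$. With $\Pi=R(X)\psi_x$, the equations give
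\begin{equation}\label{eq:boot}
\begin{gathered}
\Pi_x=(R(X)\psi_t)_t+\tfrac k2F|\nabla X|^2,\qquad X_{xx}=X_{tt}+F|\nabla X|^2,\\
M_x=(1-p(X)M)\Gamma_x .
\end{gathered}
\end{equation}
So the solution is smooth for $0<x<\pi$, and $g$ solves \eqref{eq:Einstein} there by Lemma~\ref{lem:red}. Near an endpoint, let $\mathcal K^j$ be the class of functions all of whose $t$-derivatives are $C^j$ up to that endpoint. Initially $\psi,M,\nabla X\in\mathcal K^0$.

\emph{The axis.} Suppose $\psi,M,\nabla X\in\mathcal K^j$. Then $R(X),F\in x\mathcal K^j$. Since $\Pi(t,0)=0$, we get $\Pi\in x^2\mathcal K^j$ and $\psi_x\in x\mathcal K^j$. By \eqref{eq:boot}, $\psi,M,\nabla X\in\mathcal K^{j+1}$. Hence these functions are smooth. In terms of $W=AB$ and $w=\log B$, equations \eqref{eq:reduced} read
\begin{gather*}
\Box W=6We^{2\sigma},\qquad \nabla\cdot(W\nabla w)=3We^{2\sigma},\\
2\partial_\pm(\sigma+w)\,\partial_\pm W=\partial_\pm^2W+2W(\partial_\pm w)^2 .
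\end{gather*}
They determine the Taylor series in $x$ recursively from $W=0$, $W_x>0$, $\sigma$ and $w$ on the axis. They are also invariant under $(x,W)\mapsto(-x,-W)$. So $A$ is odd and $\sigma,B$ are even, to infinite order. By \eqref{eq:bc}, $A_xe^{-\sigma}$ is constant along the axis. Taking the period of $\varphi$ to be $2\pi$ divided by this constant makes $g$ smooth there.

\emph{The boundary.} Put $s=\pi-x$. Since $\psi_x=O(s^{1+\theta})$, we have $\psi=O(s^{2+\theta})$, and the same holds for all $t$-derivatives. Hence $\Pi\in\mathcal K^0$ by \eqref{eq:boot}. Suppose $\Pi,M,\nabla X\in\mathcal K^j$. Then $1/R(X)\in s^2\mathcal K^j$ and $\psi\in s^3\mathcal K^j$, so \eqref{eq:boot} gives $\Pi,M,\nabla X\in\mathcal K^{j+1}$. Hence all these functions are smooth. Since $X_t=X_{xx}=0$ at $s=0$, we find $s^2e^{2\sigma}=1+O(s^2)$. The metric induced by $s^2g$ on the boundary is
\[
-dt^2+X_x(t,\pi)^{-2}(C_1\,d\varphi^2+C_2\,dy^2)
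\]
with positive constants $C_1,C_2$. With $dT=X_x(t,\pi)\,dt$, it is conformal to a static flat metric. We take the quotient by $(\varphi,y)\mapsto(\varphi+\varphi_0,y+y_0)$, choosing $\varphi_0$ and $y_0>0$ so that the boundary torus is similar to $\mathbb T$. This proves (ii).

\emph{Non-stationarity.} Suppose there is a timelike Killing field. Its average over the torus of translations in $(\varphi,y)$ is a timelike Killing field that commutes with $\partial_\varphi$ and $\partial_y$. It therefore annihilates $A$ and $B$, and its projection to the $(t,x)$-plane does not vanish. Thus $dA\wedge dB=0$, which means $dX\wedge d\psi=0$. This contradicts Theorem~\ref{thm:tech} and proves (i).

\emph{Completeness.} Consider a geodesic whose velocity has squared norm $\epsilon$ and whose conserved momenta are $J_\varphi,J_y$. The quantity $H=e^{2\sigma}\dot t$ obeys
\[
2\dot H=e^{-2\sigma}\,\partial_t\big[e^{2\sigma}(J_\varphi^2/A^2+J_y^2/B^2-\epsilon)\big].
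\]
The singular parts of the bracket are constant multiples of $x^{-2}$ and $s^{-2}$, so $\dot H$ is bounded. In the complete Riemannian metric $g+2e^{2\sigma}dt^2$, the squared speed is $\epsilon+2e^{-2\sigma}H^2$. It is bounded on bounded parameter intervals, so the geodesic is complete. Radial light rays join every point to the boundary in both time directions. This proves (iii).

The final assertion follows from Lemma~\ref{lem:bg} and the bounds in Theorem~\ref{thm:tech}.
\end{proof}

\section{Operator estimates}\label{sec:est}

We take $(\psi,F)\in\cP\times\cF$ as the unknowns, and construct $X$ and $M$ from them. We call a map \emph{uniformly analytic} if it is analytic and bounded on a complex ball about the origin, with radius and bound independent of $n,\Omega,\mu,\rho$. All our maps preserve reality.

\subsection{Bounds for $L^{-1}$}\label{sec:Linv}
Let $L_\omega=\omega^2+R^{-1}\partial_xR\,\partial_x-V$.

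\begin{proof}[Proof of Lemma~\ref{lem:spec}]
Let $|\operatorname{Im}\omega|\le1$ and let $\operatorname{Re}\omega$ be large. By \eqref{eq:U}, on each half of $(0,\pi)$ the equation $u''+\omega^2u=Uu$ is a Bessel equation perturbed by an analytic potential. We apply variation of constants, starting at the respective endpoints from
\[
\sqrt{\pi\omega x/2}\,J_0(\omega x)\qquad\text{and}\qquad\sqrt{\pi\omega(\pi-x)/2}\,J_{3/2}(\omega(\pi-x)).
\]
Each iteration gains a factor $O(1/\omega)$. We obtain solutions $ry_L$ and $ry_R$, analytic in $\omega$, where $y_L$ and $y_R$ satisfy the left and right boundary conditions. Hankel's expansion of the Bessel functions, and the Riemann--Lebesgue lemma applied to the first iterate, give at $x=\pi/2$
\[
\mathcal W:=R(y_Ly_R'-y_L'y_R)=-\omega\sin\Big(\pi\omega-\frac\pi4-\frac{I}{2\omega}\Big)+o(1).
\]
The eigenvalues are real, so Rouch\'e's theorem gives the first formula in \eqref{eq:omega}. The same expansions give \eqref{eq:WKB}. The singular part of $U$ does not depend on $\mu$. Hence $\partial_\mu\omega_j^2=\int\partial_\mu U_1\,(re_j)^2dx$, and \eqref{eq:WKB} gives the second formula in \eqref{eq:omega}.

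We also record pointwise bounds on the whole interval. Put $\mathfrak m=\min(1,|\omega|d)$ and $[y]=r(|y|+|y'|/|\omega|)$. On the set $|\omega|d\ge1$ we have $\int|U|\lesssim|\omega|$, so Gronwall's inequality gives $[y_L],[y_R]\lesssim1$ there. In the two remaining layers we rescale $d$ by $|\omega|$. This gives a regular singular equation with uniformly bounded coefficients. Its exponents are $\frac12,\frac12$ at $0$ and $2,-1$ at $\pi$. Near $0$ we bound $y'$ by integrating $(Ry')'=(V-\omega^2)Ry$. The result is
\begin{equation}\label{eq:yLR}
\begin{array}{llll}
x\le\pi/2:& [y_L]\lesssim\mathfrak m^{1/2},& r|y_R|\lesssim1,& [y_R]\lesssim\mathfrak m^{-1/2};\\[3pt]
x\ge\pi/2:& r|y_R|\lesssim\mathfrak m^2,\ \ [y_R]\lesssim\mathfrak m,& r|y_L|\lesssim\mathfrak m^{-1},& [y_L]\lesssim\mathfrak m^{-2}.
\end{array}
\end{equation}
The bound on $e_j$ is a special case.
\end{proof}

Define $\mathcal G$ by $(\mathcal Gf)_m=L_{|m|\Omega}^{-1}f_m$ for $|m|\ne1$. For $|m|=1$ we remove the component along $e_n$:
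\[
(\mathcal Gf)_m=L_\Omega^{-1}f_m-\frac{(f_m,e_n)}{\Omega^2-\omega_n^2}\,e_n ,
\]
understood as a limit if $\Omega=\omega_n$.

\begin{lemma}\label{lem:G}
We have $\|\mathcal Gf\|_{\cP}\lesssim\|f\|_{\cS}$, and $|(\mathcal Gf)_m|_P\lesssim|f_m|_S$ for $|m|\le3$.
\end{lemma}

\begin{proof}
Let $f$ be a function of $x$ with $|f|_S\le1$. Then
\[
\phi:=L_\omega^{-1}f=\frac1{\mathcal W}\Big(y_R\int_0^xy_LfR+y_L\int_x^\pi y_RfR\Big).
\]
By \eqref{eq:yLR}, the two integrals are $O(\mathfrak m^{1/2}d^\theta)$ and $O(1)$ on the left half of the interval. On the right half they are $O(1+d^\theta/\mathfrak m)$ and $O(\mathfrak m^2d^\theta)$. Whenever $|\mathcal W|\gtrsim|\omega|$ we therefore have
\begin{equation}\label{eq:res}
r(|\omega\phi|+|\phi'|)\lesssim\mathfrak m^\theta .
\end{equation}
This applies on the circle $|\omega-j-\frac14|=\frac23$. The function $\phi-(f,e_j)e_j/(\omega^2-\omega_j^2)$ also satisfies \eqref{eq:res} on that circle, and it is holomorphic in $\omega$ inside. By the maximum principle at each fixed $x$, it satisfies \eqref{eq:res} inside as well. At $\omega=|m|\Omega$ and $j=j(m)$, the subtracted term contributes $O(|(f,e_j)|/\delta_m)$. The part of the norm containing $L_0$ is read off from the equation.

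For $m=0$, the Wronskian is bounded away from zero by $(*)$ and continuity in $\mu$. The bounds \eqref{eq:yLR} and \eqref{eq:res} then hold with $|\omega|$ replaced by $1$. The last assertion follows from $\delta_2,\delta_3\gtrsim1$.
\end{proof}

\subsection{Bounds for $\cQ$}

\begin{lemma}\label{lem:Q}
We have $\|\cQ(b,\psi)\|_{\cS}\lesssim\|b\|_{\cJ}\|\psi\|_{\cP}$. For single harmonics, with $m=q+l$,
\begin{align}
|\cQ(b_q,\psi_l)|_S&\lesssim\min(\jb q,\jb l)^\theta\,|b_q|_J|\psi_l|_P,\label{eq:Q1}\\
|(\cQ(b_q,\psi_l),e_{j(m)})|&\lesssim\frac{\jb m\delta_m+\jb q}{\jb l}\,|b_q|_J|\psi_l|_P\qquad(m\ne0).\label{eq:Q2}
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{eq:Q1} follows from
\[
\frac{d^{1-\theta}\min(1,\jb ld)^\theta}{d+\jb q^{-1}}\le\min(\jb q,\jb l)^\theta .
\]
For \eqref{eq:Q2}, write $\cQ(b,\psi)=L_0(b\psi)-\psi L_0b$ and integrate the first term by parts. The boundary terms vanish, since $re_j$ and $re_j'$ do. It remains to use
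\[
L_0e_j=(m^2\Omega^2-\omega_j^2+V)e_j,\qquad r|\psi_l|\le\frac{|\psi_l|_P}{\jb l},\qquad \|L_0b_q\|_{L^1}\le\jb q|b_q|_J .
\]

The first sum in the $\cS$-norm is controlled by \eqref{eq:Q1} and \eqref{eq:W2}. For the second sum we distinguish two cases. If $|l|\le|q|$, we use \eqref{eq:Q1} and
\[
\jb l^\theta\alpha_m/\delta_m\lesssim\jb l^\theta\beta_m\lesssim\beta_q\alpha_l .
\]
If $|q|<|l|$, then $1/\delta_m\lesssim\jb m\lesssim\jb l$. So \eqref{eq:Q2} divided by $\delta_m$ is $O(\jb q|b_q|_J|\psi_l|_P)$, and \eqref{eq:W3} gives $\jb q\alpha_m\lesssim\beta_q\alpha_l$.
\end{proof}

\subsection{Bounds for $X$}

\begin{lemma}\label{lem:X}
For small $F\in\cF$ there is a periodic solution of $\Box X=F|\nabla X|^2$, even in $t$, with $X(t,0)=0$ and $X(t,\pi)=\pi$. The functions $\nabla\xi\in\cN$ and $\zeta,b\in\cJ$ are uniformly analytic in $F$ and vanish for $F=0$. The zero harmonics satisfy
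\begin{equation}\label{eq:static}
\sup|\xi_0'|+|\zeta_0|_J\lesssim\sup|(\Box X)_0/d| .
\end{equation}
\end{lemma}

\begin{proof}
We look for $\partial_\pm X=\exp\lambda^\pm$, where $\lambda^\pm(t,x)=\lambda(\pm t,x)$. We require
\begin{equation}\label{eq:lambda}
\partial_-\lambda=G:=Fe^{\lambda^-},\qquad \lambda^+=\lambda^-\ \text{ at }x=0,\pi,\qquad \int_0^\pi(e^\lambda)_0\,dx=\pi .
\end{equation}
First regard $G$ as given. For $m\ne0$ put $\mathcal I_m(x)=\int_0^xe^{-im\Omega x'}G_m\,dx'$. The first two conditions give
\[
\lambda_m=e^{im\Omega x}\Big(\mathcal I_m(x)+\frac{e^{-i\pi m\Omega}\mathcal I_{-m}(\pi)-e^{i\pi m\Omega}\mathcal I_m(\pi)}{2i\sin\pi m\Omega}\Big).
\]
The identity $(e^{-im\Omega x}G_m)'=e^{-im\Omega x}\big((\partial_+G)_m-2im\Omega G_m\big)$ shows that
\[
\jb m\sup|\mathcal I_m|\lesssim\sup|G_m|+\sup|(\partial_+G)_m| .
\]
Together with \eqref{eq:W1} and $\lambda_0'=G_0$, this yields
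\[
\|\lambda\|_{\cN}+\|\partial_-\lambda\|_{\cC}\lesssim\|G\|_{\cC}+\|\partial_+G\|_{\cC}+\Big|\int_0^\pi\lambda_0\,dx\Big| .
\]
Now $\partial_+G=e^{\lambda^-}(\partial_+F+F\partial_+\lambda^-)$, and $\partial_+\lambda^-$ is the time reflection of $\partial_-\lambda$. The third condition in \eqref{eq:lambda} reads $\int\lambda_0=-\int(e^\lambda-1-\lambda)_0$. Hence \eqref{eq:lambda} is solved by contraction in the norm on the left, and $\lambda$ is uniformly analytic in $F$.

Since $\partial_-e^{\lambda^+}=Fe^{\lambda^++\lambda^-}=\partial_+e^{\lambda^-}$, there is a function $X$ with the required derivatives and $X(0,0)=0$. It solves the wave equation, and $X_t=0$ at both ends. Thus $X=\int_0^xX_x$ is periodic and even in $t$, and $X(t,\pi)=\pi$.

To estimate $\zeta$, put
\[
g_m=\sup\,(\jb m|\xi_m|+|\xi_m'|)+\jb m^{-1}\sup|(\Box X)_m/d| .
\]
Since $\Box X/d\in\cC$ and $\beta_m\lesssim\jb m\alpha_m$, we have $\sum\beta_mg_m\lesssim\|F\|_{\cF}$. Moreover $|\xi_m|\lesssim g_md$, and so $|\xi_m''|\lesssim\jb m^2g_md$. The function $d^2\zeta_m'=\xi_m'\sin x-\xi_m\cos x$ vanishes at both ends and has derivative $(\xi_m''+\xi_m)\sin x$. Therefore
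\[
|\zeta_m'|\lesssim g_m\min(\jb m^2d,\,1/d),\qquad \int_0^\pi|\zeta_m'|/d\ dx\lesssim\jb mg_m .
\]
As $L_0\zeta=\Box X/d+\zeta+(R'/R-2\cot x)\zeta_x$, we conclude that $|\zeta_m|_J\lesssim g_m$. For $m=0$ this gives \eqref{eq:static}, because $\xi_0''=(\Box X)_0$ and $\xi_0$ vanishes at both ends.

Finally, $b=(R(x+\zeta\sin x)/R(x))^{1/2}-1$ is holomorphic in $(x,\zeta)$ near $[0,\pi]\times\{0\}$. By \eqref{eq:ends}, its partial derivative in $x$ vanishes at $x=0$ and $x=\pi$. The coefficient of $\zeta^j$ in its Taylor series thus has $\cJ$-norm at most $C^j$, and the series converges in the algebra $\cJ$. Its linear term is $R'\xi/(2R)$.
\end{proof}

Expanding in $\zeta$ in the same way shows that $p(X)$, $p'(X)/d$, $p''(X)$ and $r\,p'(X)/R(X)$ are uniformly analytic in $F$, with values in $\cN$.

\subsection{Bounds for $M$}
Given $(\psi,F)$, let $X$ be as in Lemma~\ref{lem:X}. We define $M$ by the linear ordinary differential equation
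\begin{equation}\label{eq:Mx}
M_x=(1-p(X)M)\Gamma_x,\qquad M(t,0)=k\big(1-e^{2\psi(t,0)}\big).
\end{equation}
The other half of \eqref{eq:M} is the vanishing of $D:=M_t-(1-p(X)M)\Gamma_t$.

\begin{lemma}\label{lem:M}
The function $M$ is uniformly analytic in $(\psi,F)$ for the norm $\|M\|_{\cC}+\|\nabla M\|_{\cC'}$. In this norm,
\[
M=-2k\psi+O\big(\mu+\|\psi\|_{\cP}^2+\|F\|_{\cF}^2\big).
\]
Moreover $D(t,0)=0$ and
\begin{multline}\label{eq:D}
D_x+p(X)\Gamma_xD=2(1-p(X)M)\,\cE\,\Big(\frac{\partial_-\psi}{\partial_-X}-\frac{\partial_+\psi}{\partial_+X}\Big)\\
-\big[(1-p(X)M)F+p'(X)M\big](X_t\Gamma_x-X_x\Gamma_t).
\end{multline}
\end{lemma}

\begin{proof}
By \eqref{eq:sup}, $T_\pm=(1+b)^2(r\partial_\pm\psi)^2/\partial_\pm X$ lies in $\cC$, and $\Gamma_\pm$ is small in $\cC'$. Since $\int_0^x$ maps $\cC'$ to $\cC$, a Neumann series solves \eqref{eq:Mx} with $M\in\cC$ and $M_x\in\cC'$. On the axis $T_\pm=X_t=0$ and $1-pM=e^{2\psi}$, so $D(t,0)=0$.

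Using only $\Box X=F\,\partial_+X\,\partial_-X$, one finds
\[
\partial_\mp T_\pm=2\,\nabla\cdot(R(X)\nabla\psi)\,\frac{\partial_\pm\psi}{\partial_\pm X}-R'(X)\,\partial_+\psi\,\partial_-\psi-FT_\pm\,\partial_\mp X .
\]
Consequently
\[
\partial_t\Gamma_x-\partial_x\Gamma_t=\partial_+T_--\partial_-T_+
=2\cE\Big(\frac{\partial_-\psi}{\partial_-X}-\frac{\partial_+\psi}{\partial_+X}\Big)-F(X_t\Gamma_x-X_x\Gamma_t).
\]
Differentiating $D$ in $x$ and inserting \eqref{eq:Mx} now gives \eqref{eq:D}.

By \eqref{eq:E} and Lemma~\ref{lem:Q}, $\cE/r\in\cC'$. So the right side of \eqref{eq:D} is uniformly analytic with values in $\cC'$. The same Neumann series gives $D\in\cC$, and hence $M_t\in\cC'$.

The construction is also analytic in the coefficient $\mu$ that appears explicitly in $\Gamma_\pm$, if we regard it as an independent variable. When that coefficient is zero, the linear part of \eqref{eq:Mx} has the solution $-2k\psi$. Cauchy's estimates give the stated expansion.
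\end{proof}

\subsection{The fixed point}
Our approximate solution is the normal mode
\[
\psi^0=2\varepsilon\,e_n(x)\cos\Omega t,\qquad \varepsilon=\frac{\sqrt{\pi\mu}}{2\Omega}.
\]
The amplitude is chosen so that the mean of $T_++T_-$ cancels the term $2\mu$ in $\Gamma_x$ to leading order. With $f$ and $\widehat M$ as in \eqref{eq:f}, define
\[
\mathcal T(\psi,F)=\big(\psi^0+\mathcal Gf,\ -p'(X)\widehat M\big).
\]

\begin{lemma}\label{lem:fix}
For $2\le\rho\le\rho_*:=h^{3\theta-1/2}$, the map $\mathcal T$ has a real fixed point, independent of $\rho$, with
\begin{equation}\label{eq:apriori}
\|\psi\|_{\cP}+\|F\|_{\cF}\lesssim\rho\,h^{1/2-2\theta}.
\end{equation}
The number
\[
\Lambda(\mu)=(\Omega^2-\omega_n^2)\,\varepsilon-(f_1,e_n)
\]
is continuous in $\mu$. If it vanishes, then $(X,\psi,M)$ solves \eqref{eq:X}--\eqref{eq:M} and \eqref{eq:bc}.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:M}, $\widehat M\in\cC$ and $\nabla\widehat M\in\cC'$. Since $p'(X)/d\in\cC$, the second component of $\mathcal T$ lies in $\cF$. By \eqref{eq:embed}, $d^{1-\theta}\widehat M\in\cN$. The other factors of $rS$ lie in $\cN$, so $S\in\cS$. Lemmas~\ref{lem:G} and \ref{lem:Q} now show that $\mathcal T$ is uniformly analytic. The linear part of $S$ is $V\psi$. Hence, for $Z=(\psi,F)$,
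\[
\mathcal T(Z)=(\psi^0,\,2kp'\psi)+O(\mu+\|Z\|^2),
\]
and the remainder has derivative $O(\mu+\|Z\|)$. In the norm $\|\psi\|_{\cP}+c\|F\|_{\cF}$, with a small fixed $c$, the map therefore has Lipschitz constant at most $\frac12$ on a fixed ball. Since $u_1\lesssim\sqrt h$,
\[
\|\psi^0\|_{\cP}\lesssim\alpha_1\sqrt\mu\lesssim\rho\,h^{1/2-2\theta}\le h^\theta .
\]
The contraction principle gives the fixed point and \eqref{eq:apriori}. Uniqueness for $\rho=2$ shows that it does not depend on $\rho$.

The ratio of two of the background functions $R$ is analytic, with derivative $O(d)$. So the space $\cP$ does not depend on $\mu$, and its norm varies continuously. Fix a small $Z$ in the space with $\rho=\rho_*$. Each harmonic of $\mathcal T(Z)$ is continuous in $\mu$, and the tails are uniformly small in the norm with $\rho=2$. Thus $\mathcal T(Z)$ is continuous in $\mu$ in the latter norm. The contraction is uniform, so the fixed point and $\Lambda$ are continuous too.

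At the fixed point, \eqref{eq:X}, \eqref{eq:bc} and \eqref{eq:Mx} hold, and the square bracket in \eqref{eq:D} vanishes. Also
\begin{equation}\label{eq:defect}
\cE=2\Lambda\,R(1+b)\,e_n\cos\Omega t .
\end{equation}
If $\Lambda=0$, then $\cE=0$, and \eqref{eq:D} gives $D=0$.
\end{proof}

\section{Solution of the bifurcation equation}\label{sec:bif}

It remains to choose $\mu$ so that $\Lambda(\mu)=0$. In this section, $g=\tO(\kappa)$ means
\[
\sum_m2^{|m|}\sup|g_m|\lesssim h^{-C\theta}\kappa ,
\]
where $C$ is an absolute constant, and we use the same notation for numbers. Only finitely many such constants occur. We take $\theta$ so small that each $C\theta$ is less than $\frac14$.

Write $e=e_n$ and $P=Ree'$. By Lemma~\ref{lem:spec}, \eqref{eq:gap} and \eqref{eq:sup},
\begin{gather*}
\mu,\ \varepsilon,\ \Omega^2-\omega_n^2,\ r\psi^0=\tO(h^2),\\
\psi^0=\tO(h^{3/2}),\qquad r\nabla\psi^0=\tO(h),\qquad |P|\lesssim\Omega .
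\end{gather*}
The function $\widetilde V=V+\Omega^2-\omega_n^2$ is bounded, and $(Re')'=(\widetilde V-\Omega^2)Re$. This implies
\begin{align}
R(e'^2-\Omega^2e^2)&=P'-\widetilde VRe^2,\label{eq:P1}\\
R'(e'^2+\Omega^2e^2)&=-P''-4\Omega^2P+(\widetilde VRe^2)'+2\widetilde VP .\label{eq:P2}
\end{align}

\subsection{Sizes of the harmonics}
Put $\psi^\flat=\psi-\psi^0$ and $N=M+2k\psi$.

\begin{lemma}\label{lem:sizes}
At the fixed point the following hold.
\begin{enumerate}
\item[(a)] $\sum2^{|m|}|\psi^\flat_m|_P$, $N$ and $\Lambda$ are $\tO(h^{5/2})$.
\item[(b)] Each of $\nabla\xi$, $\zeta$, $b$ has harmonics $\pm1$ of size $\tO(h^2)$, and the sum of its other harmonics is $\tO(h^{5/2})$. For $\zeta$ and $b$ this holds with $|\cdot|_J$ in place of the supremum.
\item[(c)] $|b_2-R'\xi_2/(2R)|_J=\tO(h^{7/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first use \eqref{eq:apriori} and Lemma~\ref{lem:X} with $\rho=\rho_*$. Since $v_1,v_2\gtrsim h^{-1/2}$ and $v_m\ge1$, this gives (b) except for the zero harmonics. Since $u_m\ge\sqrt h$, it also gives
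\begin{equation}\label{eq:tail}
\sum_{|m|\ge4}2^{|m|}|\psi_m|_P=\tO(h^{5/2}).
\end{equation}
Next, let
\[
\Delta=\sum2^{|m|}\big(|\psi^\flat_m|_P+\sup|N_m|\big),\qquad \tau=h^{3/2}+\Delta .
\]
By \eqref{eq:apriori} with $\rho=2$, we have $\Delta=\tO(h^{1/2})$. The functions $\psi$, $M$ and $\Box X/d$ are $\tO(\tau)$. By \eqref{eq:static}, so are $\nabla\xi$ and $\zeta$. The expression $\sum2^{|m|}\jb m^{1/2}|\cdot|_J$ is an algebra norm, by \eqref{eq:Jalg} and $\jb q\le2\jb m\jb l$. In this norm
\begin{equation}\label{eq:bnorm}
\zeta,\ b=\tO(\tau),\qquad b-R'\xi/(2R)=\tO(\tau^2).
\end{equation}

By \eqref{eq:Mx}, $N(t,0)=\tO(\tau^2)$ and
\begin{align*}
N_x&=-p(X)M\Gamma_x+T_++T_--2\mu X_x\\
&=\big[4\varepsilon^2R(e'^2+\Omega^2e^2)-2\mu\big]+4\varepsilon^2R(e'^2-\Omega^2e^2)\cos2\Omega t+d^{-1/2}\,\tO\big(\tau(h+\Delta)\big).
\end{align*}
The integral in $x$ of the square bracket is $\tO(h^3)$, by \eqref{eq:WKB} and the choice of $\varepsilon$. The integral of the next term is $\tO(h^3)$ by \eqref{eq:P1}. Thus $N=\tO(\tau(h+\Delta))$.

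Now $r(S-V\psi)=-\frac k2(rp'/R)N+\tO(\tau^2)$. Together with \eqref{eq:Q1} and \eqref{eq:bnorm}, this gives $|f_m|_S=\tO(\tau(h+\Delta))$ for $|m|\le3$. Lemma~\ref{lem:G} and \eqref{eq:tail} then yield
\[
\Delta=\tO\big(h^{5/2}+\tau(h+\Delta)\big)=\tO\big(h^{5/2}+h^{1/2}\Delta\big).
\]
Hence $\Delta=\tO(h^{5/2})$ and $\tau=\tO(h^{3/2})$. This proves (a), and (c) follows from \eqref{eq:bnorm}. Finally $M_0=N_0-2k\psi^\flat_0=\tO(h^{5/2})$, so $(\Box X)_0/d=\tO(h^{5/2}+\tau^2)$. Now \eqref{eq:static} and \eqref{eq:bnorm} complete (b).
\end{proof}

\subsection{The frequency shift}

\begin{lemma}\label{lem:shift}
As $n\to\infty$, uniformly in $\Omega$ and $\mu$,
\[
(f_1,e)=-\frac{\varepsilon\mu}{4\pi k}\,(1+o(1)).
\]
\end{lemma}

\begin{proof}
Since $\varepsilon\mu\gtrsim h^4$, we may discard all contributions of size $\tO(h^{9/2})$.

\emph{The function $N$.} By \eqref{eq:D}, \eqref{eq:defect} and Lemma~\ref{lem:sizes}(a), $D=\tO(h^{7/2})$. Also $M=-2k\psi^0+\tO(h^{5/2})$. Therefore
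\begin{align*}
N_t&=-p(X)M\Gamma_t+T_+-T_--2\mu X_t+D\\
&=4R\psi^0_x\psi^0_t-4k^2p\,\psi^0\psi^0_t+d^{-1/2}\,\tO(h^{7/2}).
\end{align*}
The two explicit terms have no first harmonic, and the second of them is $d^{-1/2}\tO(h^{5/2})$. Dividing the $m$th harmonic by $im\Omega$, we obtain
\begin{equation}\label{eq:N12}
N_1=d^{-1/2}\,\tO(h^{9/2}),\qquad N_2=2\varepsilon^2P+d^{-1/2}\,\tO(h^{7/2}).
\end{equation}
Since $d^{1/2}M=\tO(h^2)$ and $|p'|\lesssim d$, equation \eqref{eq:X} gives $\Box X=-p'M+\tO(h^{7/2})$. Moreover $r\psi_2=\tO(h^{7/2})$. Hence
\begin{equation}\label{eq:xi2}
\xi_2''+4\Omega^2\xi_2=-2\varepsilon^2p'P+\tO(h^{7/2}).
\end{equation}

\emph{The term $S-V\psi$.} Write
\[
r\,\frac{p'(X)}{R(X)}(1+b)|\nabla X|^2=\frac{rp'}{R}+w .
\]
The function $w$ has the structure described in Lemma~\ref{lem:sizes}(b). We have
\[
r(S-V\psi)=-\frac k2\Big[\frac{rp'}{R}(N+pM^2)+wM\Big]+\tO(h^{9/2}).
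\]
A product of two harmonics $\pm1$ has no first harmonic. So the first harmonics of $M^2$ and $wM$ are $d^{-1/2}\tO(h^{9/2})$. With \eqref{eq:N12}, this shows that $((S-V\psi)_1,e)=\tO(h^{9/2})$.

\emph{The term $\cQ$.} By \eqref{eq:Q1}, $\cQ(b,\psi^\flat)$ contributes $\tO(h^2\cdot h^{5/2})$. By \eqref{eq:Q2}, $\cQ(b_0,\psi^0_1)$ contributes $\tO(h\cdot h^{5/2}\cdot h)$. Only
\[
\cQ(b_2,\psi^0_{-1})=\varepsilon\big(b_2\widetilde Ve+2b_2'e'-4\Omega^2b_2e\big)
\]
remains. We integrate by parts and then replace $2Rb_2$ by $R'\xi_2$. By Lemma~\ref{lem:sizes}(c), this changes $b_2$ by $(1+\Omega d)^{-1}\tO(h^{7/2})$. Up to errors $\tO(h^{9/2})$, we get
\begin{align*}
(\cQ(b_2,\psi^0_{-1}),e)&=-2\varepsilon\int_0^\pi b_2R(e'^2+\Omega^2e^2)\,dx
=-\varepsilon\int_0^\pi\xi_2R'(e'^2+\Omega^2e^2)\,dx\\
&=\varepsilon\int_0^\pi(\xi_2''+4\Omega^2\xi_2)P\,dx=-2\varepsilon^3\int_0^\pi p'P^2\,dx .
\end{align*}
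The third equality uses \eqref{eq:P2}, the vanishing of $\xi_2$ and $P$ at both ends, and $|\xi_2'|+\Omega|\xi_2|=\tO(h^{5/2})$. The fourth uses \eqref{eq:xi2}.

By \eqref{eq:WKB}, $P^2/\Omega^2$ converges weakly to $1/(2\pi^2)$. Also $\int_0^\pi p'\,dx=-1/k$ and $\varepsilon^2\Omega^2=\pi\mu/4$. The last expression is therefore $(1+o(1))\,\varepsilon\mu/(4\pi k)$. It enters $f$ with a minus sign.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
By Lemma~\ref{lem:shift} and \eqref{eq:omega},
\[
\Lambda(\mu)/\varepsilon=\Omega^2-\omega_n(0)^2+(\gamma+o(1))\mu ,
\]
where $\gamma>0$ by $(*)$. By \eqref{eq:gap}, this is negative at $\mu=h^2$ and positive at $\mu=h^{2-2\theta}$. So $\Lambda$ has a zero in between. Lemma~\ref{lem:fix} gives the solution, and the bounds follow from \eqref{eq:apriori} and Lemmas~\ref{lem:X} and \ref{lem:M}.

Finally, take $t=\pi/(2\Omega)$ and a point $x$ near $\pi/2$ with $|e(x)|\gtrsim1$. By Lemma~\ref{lem:sizes}, at this point $|X_x\psi_t|\gtrsim\sqrt\mu\ge h$, while $X_t\psi_x=\tO(h^3)$. Hence $dX\wedge d\psi\not\equiv0$.
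\end{proof}

\appendix

\section{Construction of the static backgrounds}\label{app:A}

\begin{proof}[Proof of Lemma~\ref{lem:bg}]
We apply Lemma~\ref{lem:red} with the unscaled soliton \eqref{eq:soliton} as background, and with $\nu=\mu$. For the soliton $z'=-a$ and $a'=\frac32z^2$, so
\begin{equation}\label{eq:sol}
R=\frac a{z^2},\qquad k=\frac32,\qquad p=\frac{2z^3}{4-z^3}.
\end{equation}
For static solutions we regard $u=X_x$, $\psi$ and $M$ as functions of $X\in[0,\ell]$. Equations \eqref{eq:X}--\eqref{eq:M} hold if
\begin{equation}\label{eq:ODE}
\begin{gathered}
u'=-\frac{p'Mu}{1-pM},\qquad \psi'=\frac{k(u-1)}{2Ru},\\
M'=(1-pM)\Big(-2k\psi'+2R\psi'^2+\frac{2\mu}{u^2}\Big).
\end{gathered}
\end{equation}
We take $u(0)=1$ and $\psi(0)=M(0)=0$. The only singular coefficient is $1/R$, whose simple pole at $0$ is cancelled by $u-1$. In integral form, \eqref{eq:ODE} is an analytic equation for bounded holomorphic functions on a convex neighbourhood of $[0,\ell]$. Its linearisation at the trivial solution is of Volterra type, hence invertible. The implicit function theorem gives a solution analytic in $(X,\mu)$.

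Set $x=\int_0^XdX/u$, which ranges over an interval $[0,\ell_\mu]$. The new metric has area function $R(X(x))$ and the same constant $k$. From \eqref{eq:ODE}, $u=1+O(X^3)$ and $u=u(\ell)+O((\ell-X)^3)$. So the expansions \eqref{eq:ends} are inherited from the soliton. Finally we rescale $t$ and $x$ so that the interval has length $\pi$. With $c=\ell_\mu/\pi$, this replaces $(k,\mu)$ by $(ck,c^2\mu)$, and we use $c^2\mu$ as the new parameter.
\end{proof}

\section{Verification of condition $(*)$}\label{app:B}

\begin{lemma}
Condition $(*)$ holds.
\end{lemma}

\begin{proof}
The quantities $\ell_\mu I$ and $\ell_\mu\mu/k$ are invariant under rescaling. We may therefore work with the unscaled family of Appendix~\ref{app:A}. Divergent integrals below are finite parts.

\emph{A formula for $I$.} For any of the backgrounds, the last equation of \eqref{eq:reduced} reads
\[
R''-2\sigma'R'-\frac{R'^2-k^2}{2R}=-2\mu,\qquad\text{where } R''=6Re^{2\sigma}.
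\]
At the axis this gives $\sigma'(0)=\mu/k$. Differentiating it gives $\sigma''=(R'^2-k^2)/(4R^2)$. Hence
\[
U=\Big(\frac{R'}{2R}+\sigma'+\frac{k^2p}R\Big)'+\frac{5k^2}{4R^2}.
\]
By \eqref{eq:ends}, the only constant term in the Laurent expansions of the bracket at the two ends is $\sigma'(0)$. With $K=\int k^2R^{-2}dx$ we obtain
\begin{equation}\label{eq:I}
I=\frac54K-\frac\mu k,\qquad \ell_\mu\Big(I-\frac\mu{4k}\Big)=\frac54\,\ell_\mu\Big(K-\frac\mu k\Big).
\end{equation}

\emph{The first two conditions.} From here on $R,p,k$ are given by \eqref{eq:sol}. Put
\[
\eta=\int_0^\ell z\,dx,\qquad w=Rp=\frac{2az}{4-z^3},\qquad E=-Rp'=\frac{24a^2}{(4-z^3)^2},\qquad e_*=k+k^2p .
\]
Direct differentiation gives
\begin{equation}\label{eq:ids}
\begin{gathered}
w'=1-E,\qquad E'=-p'e_*,\qquad e_*'=-\frac{k^2E}R,\\
\frac{k^2}{R^2}=-\frac32\Big(\frac{z^2}a\Big)'-3z,\qquad \frac{k^2E}{R^2}=\frac{54z^4}{(4-z^3)^2}=3(zw)'+3z .
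\end{gathered}
\end{equation}
Thus $(Re_*')'=k^2p'e_*$. So $e_*$ is the regular solution at frequency zero, and $e_*(\ell)=k\neq0$. Zero is therefore not an eigenvalue. Also $K=-3\eta$, so $I=-15\eta/4<0$.

\emph{The third condition.} Let a dot denote $\partial_\mu$ at $\mu=0$, and put $\Theta=(\ell_\mu K)^{\displaystyle\cdot}$. By \eqref{eq:I}, we must show that $\Theta<2\ell/3$. Since $\ell_\mu=\int dX/u$ and $K=\int k^2R^{-2}dX/u$,
\[
\Theta=-\int_0^\ell\Big(\frac{\ell k^2}{R^2}-3\eta\Big)\dot u\,dx .
\]
By \eqref{eq:ODE}, $\dot u'=-p'\dot M$ and $\dot M'=2-k^2\dot u/R$, with zero initial values. Then \eqref{eq:ids} gives $(E\dot M-e_*\dot u)'=2E$. Therefore
\[
\Big(\frac{\dot u}E\Big)'=\frac{2(x-w)}{RE}\ge0 .
\]
Define
\[
H(x)=\int_0^xE\Big(\frac{\ell k^2}{R^2}-3\eta\Big)=3\ell\Big(zw+\int_0^xz\Big)-3\eta(x-w).
\]
Then $H(0)=H(\ell)=0$, and integration by parts gives
\begin{equation}\label{eq:Theta}
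\Theta=\int_0^\ell\frac{2(x-w)}{RE}\,H\,dx .
\end{equation}

We claim that $H\le6\ell w$. Both sides vanish at $0$ and at $\ell$. With $c=\eta/\ell$,
\[
(6\ell w-H)'=\frac{6\ell\,q(z)}{(4-z^3)^2},\qquad q(z)=z^6-9z^4+(16-12c)z^3+12c-8 .
\]
The number $c$ is the mean of $z\in(0,1)$ for an increasing density, proportional to $(1-z^3)^{-1/2}$. So $c>\frac12$. Hence $q(1)=0$ and $q'(1)=18-36c<0$, and $q$ has a further root greater than $1$. By Descartes' rule, $q$ has at most three positive roots, so at most one lies in $(0,1)$. Thus $(6\ell w-H)'$ is positive for small $x>0$ and changes sign at most once. This proves the claim.

Inserting the claim in \eqref{eq:Theta} gives $\Theta\le\ell\int_0^\ell(x-w)\Phi'\,dx$, where
\[
\Phi=-\frac{2z}a+\frac25za-\frac85x,\qquad \Phi'=\frac{z^3(4-z^3)}{a^2}=\frac{12w}{RE}.
\]
We have $\Phi+w\Phi'=-\frac85(za+x)$ and $\int_0^\ell za\,dx=\frac12$. Also $x\Phi\to-\frac43$ as $x\to0$. Hence
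\[
\int_0^\ell(x-w)\Phi'\,dx=\big[x\Phi\big]_0^\ell+\frac85\int_0^\ell(za+x)\,dx=\frac{32}{15}-\frac45\ell^2 .
\]
This is less than $\frac23$ exactly when $\ell^2>\frac{11}6$, which holds because $\ell>1.4$.
\end{proof}

\end{document}
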